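\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\title{The number of triangulated three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the simplicial complexes that triangulate a closed three-dimensional manifold, in two ways. First, we show that the number of those with $n$ tetrahedra is $n^{n/10}$ up to a factor exponential in $n$. Second, we show that the number of those with $v$ vertices is $v^{(1/10+o(1))v^2}$. The construction behind the second result also shows that the connected sum of $h$ copies of $S^2\times S^1$ has a triangulation with $(1+o(1))\sqrt{20h}$ vertices, which is asymptotically optimal. In every dimension $d\geq3$ we prove that at most $C_d^n\,n^{n/4}$ triangulated $d$-manifolds have $n$ facets. To our knowledge, these upper bounds are new even for spheres. They come from a greedy decomposition of the dual graph, an idea that we take from the study of sparse random graphs with many triangles.
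\end{abstract}

\maketitle

\section{Introduction and main results}
\label{S1}

\subsection{Background and motivation}
\label{S1.1}

A \emph{triangulated $d$-manifold} is a finite simplicial complex whose underlying space is a closed connected $d$-dimensional manifold. Let $T_d(n)$ be the number of triangulated $d$-manifolds with $n$ facets, counted up to simplicial isomorphism. We are interested in fixed $d\geq3$ and $n\to\infty$.

\medskip
\paragraph{\bf Triangulations.}
A triangulation is assembled from $n$ simplices by gluing their sides in pairs. Counting all pairings gives
\begin{equation}
\label{trivial}
T_d(n)\leq C^n\,n^{(d-1)n/2}.
\end{equation}
It is known that $T_d(n)$ grows faster than exponentially (see Benedetti and Ziegler \cite{BZ}). For $d=2$ every pairing produces a surface. For $d\geq3$ the links must be spheres, which is a severe restriction on the pairing. Our first question is how severe: \emph{What is the coefficient of $n\log n$ in $\log T_3(n)$?}

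\medskip
\paragraph{\bf Spheres.}
Such counts arise in simplicial quantum gravity, where one sums over all triangulations of a given size (Ambj{\o}rn, Durhuus and J\'onsson \cite{ADJ}). Gromov \cite{Gro} asked whether the $3$-sphere has only exponentially many triangulations with $n$ tetrahedra. Exponential bounds are known for restricted classes, such as the locally constructible triangulations (Durhuus and J\'onsson \cite{DJ}, Benedetti and Ziegler \cite{BZ}) and those with a discrete Morse function that has boundedly many critical cells (Benedetti \cite{Ben}). For unrestricted triangulations of spheres, all upper bounds that we know of have the form $n^{cn}$.

\medskip
\paragraph{\bf Back to manifolds.}
The closest earlier work is by Chapuy and Perarnau \cite{CP}, following Rivasseau \cite{Riv}. It concerns \emph{coloured} triangulations. These are cell complexes, not necessarily simplicial, whose vertices carry $d+1$ colours with every colour appearing in every facet. Chapuy and Perarnau show that there are $n^{n/6}\ee^{O(n)}$ coloured triangulations of orientable $3$-manifolds with $n$ tetrahedra, and they give non-matching bounds for $d\geq4$. Their argument relies on the colouring. A simplicial complex can be coloured by barycentric subdivision, but for $d=3$ this multiplies $n$ by $24$, and the resulting bound is weaker than \eqref{trivial}. As far as we know, the coefficient for simplicial complexes had not been determined. We show that it is $\frac1{10}$.

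\medskip
\paragraph{\bf Few vertices.}
A triangulated $3$-manifold with $v$ vertices has at most $v^2/2$ tetrahedra, so there are at most $v^{(1+o(1))v^2}$ of them. For spheres, the study of this count goes back to Kalai \cite{Kal}, and Nevo, Santos and Wilson \cite{NSW} constructed $2^{\Omega(v^2)}$ triangulated $3$-spheres. This leads to our second question: \emph{How many triangulated $3$-manifolds have $v$ vertices, and in particular, is the factor $\log v$ in the exponent needed?} We show that it is, and we identify its coefficient.

\medskip
\paragraph{\bf Greedy decompositions.}
Our approach comes from Chakraborty, van der Hofstad and den Hollander \cite{CHH}, who estimate the probability that a sparse random graph has many vertices in triangles. They discard redundant edges and split what remains greedily into small pieces, each attached to earlier pieces. The coefficient of $n\log n$ is then read off from the number of ways in which the pieces can be attached. We apply this scheme to the dual graph of a triangulation, which is a sparse graph with many short cycles. A gluing is redundant when it closes the cycle around a face of codimension two. The pieces are the stars of the faces of codimension three, and we extract them in a random order.

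\medskip
\paragraph{\bf Organisation of this section.}
Section~\ref{S1.2} fixes notation. Sections~\ref{S1.3} and \ref{S1.4} answer the two questions above, and Section~\ref{S1.5} treats higher dimensions. Section~\ref{S1.6} discusses the origin of the tools and the problems that remain.

\subsection{Introductory notation}
\label{S1.2}

Let $M$ be a triangulated $d$-manifold. A face with $d+1$ vertices is a \emph{facet}, a face with $d$ vertices is a \emph{ridge}, and a face with $d-1$ vertices is a \emph{hinge}. We write $\cB(M)$ for the set of faces with $d-2$ vertices, so that $\cB(M)$ is the vertex set when $d=3$. The link of every non-empty face of $M$ is a homology manifold with the homology of a sphere (see \cite[\S63]{Mun}). We use the following standard consequences.
\begin{enumerate}
\item[(F1)] Every ridge lies in exactly two facets, and the link of every hinge is a cycle.
\item[(F2)] For every face $\sigma$, possibly empty, any two facets containing $\sigma$ are joined by a sequence of facets in which consecutive terms share a ridge containing $\sigma$.
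\item[(F3)] The link $S_\sigma$ of every $\sigma\in\cB(M)$ is a triangulated $2$-sphere.
\end{enumerate}
By (F1) and (F2), an isomorphism is determined by the image of one ordered facet. Hence, if $M$ has $n$ facets, then
\begin{equation}
\label{aut}
|\mathrm{Aut}(M)|\leq (d+1)!\,n.
\end{equation}
For a graph $G$ and a vertex set $W$, we write $\beta(G[W])$ for the number of components of the induced subgraph, with value $0$ when $W=\emptyset$. We abbreviate
\[
\kappa=(d-1)(d+2),
\]
which equals $10$ for $d=3$. The letter $C$ denotes constants that may depend on $d$.

\subsection{Triangulations with a given number of tetrahedra}
\label{S1.3}

Let $T_3(n,v)$ be the number of triangulated $3$-manifolds with $n$ tetrahedra and $v$ vertices.

\begin{thm}{\bf [Counting by tetrahedra]}
\label{thm-tets}
There is a constant $C$ such that, for all large $n$,
\begin{equation}
\label{main1}
C^{-n}\,n^{n/10}\leq T_3(n)\leq C^n\,n^{n/10}.
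\end{equation}
More precisely,
\begin{equation}
\label{main2}
C^{-n}\,n^{(n-3v)/10}\leq T_3(n,v)\leq C^n\,n^{(n-3v)/10},
\end{equation}
where the upper bound holds for all $v$, and the lower bound holds for $n/\log n\leq v\leq n/3$. The lower bounds are attained by triangulations of connected sums of copies of $S^2\times S^1$.
\end{thm}

Dividing \eqref{main2} by \eqref{main1} and summing over $v$ gives the following large deviation estimate.

\begin{cor}{\bf [Vertices of a random triangulated $3$-manifold]}
\label{cor-ld}
Let $V_n$ be the number of vertices of a uniformly chosen triangulated $3$-manifold with $n$ tetrahedra. Uniformly in $n/\log n\leq v\leq n/3$,
\[
\log\mathbb{P}(V_n\geq v)=-\tfrac3{10}\,v\log n+O(n).
\]
In particular, $V_n=O(n/\log n)$ with probability tending to $1$.
\end{cor}

\begin{rmk}{\bf [Structure of the proof of Theorem \ref{thm-tets}]}
$\mbox{}$\\
(a) The lower bounds follow from Theorem~\ref{thm-lower} in Section~\ref{S2}. We add handles to a sphere. Each handle costs ten tetrahedra and no vertices, and contributes a factor of order $n$ to the count.\\
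(b) The upper bounds follow from Theorem~\ref{thm-upper} in Section~\ref{S3}. We show that every triangulation can be recovered from $n+(n-3v)/10$ of its $2n$ gluings, together with $O(n)$ further bits. The main step is the decomposition in Lemma~\ref{lem-decomp}.\hfill$\blacksquare$
\end{rmk}

\subsection{Triangulations with a given number of vertices}
\label{S1.4}

Let $U(v)$ be the number of triangulated $3$-manifolds with $v$ vertices.

\begin{thm}{\bf [Counting by vertices]}
\label{thm-vertices}
As $v\to\infty$,
\[
\log U(v)=\bigl(\tfrac1{10}+o(1)\bigr)\,v^2\log v.
\]
\end{thm}

Let $v_{\min}(h)$ be the least number of vertices in a triangulation of the connected sum of $h$ copies of $S^2\times S^1$. Lutz, Sulanke and Swartz \cite{LSS}, using work of Novik and Swartz \cite{NS}, obtained the Heawood-type inequality
\begin{equation}
\label{heawood}
(v_{\min}(h)-4)(v_{\min}(h)-5)\geq 20h.
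\end{equation}
Triangulations attaining this kind of bound are rare, and we know of only finitely many in dimension three (see Burton, Datta, Singh and Spreer \cite{BDSS2}). Our construction shows that \eqref{heawood} is asymptotically sharp.

\begin{thm}{\bf [Asymptotic Heawood theorem in dimension three]}
\label{thm-heawood}
As $h\to\infty$,
\[
v_{\min}(h)=(1+o(1))\sqrt{20h}.
\]
\end{thm}

\begin{rmk}{\bf [Structure of the proof of Theorems \ref{thm-vertices} and \ref{thm-heawood}]}
Both proofs are in Section~\ref{S4}. We take two manifolds on disjoint vertex sets and join them by handles that use almost every pair of vertices between the two sets (Lemma~\ref{lem-doubling}). Each repetition of this step halves the proportion of unused pairs.\hfill$\blacksquare$
\end{rmk}

\subsection{Higher dimensions}
\label{S1.5}

The exponent in \eqref{trivial} grows linearly with $d$. Our last theorem shows that the true exponent stays bounded.

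\begin{thm}{\bf [A dimension-free exponent]}
\label{thm-high}
Let $d\geq4$ and
\[
a_d=\frac{d^2-2d+4}{4(d-1)(d+2)}<\frac14.
\]
There is a constant $C$ such that, for all large $n$ with $(d+1)n$ even,
\[
C^{-n}\,n^{n/((d-1)(d+2))}\leq T_d(n)\leq C^n\,n^{a_dn}.
\]
\end{thm}

The parity condition is necessary, because there are $(d+1)n/2$ ridges.

\subsection{Discussion}
\label{S1.6}

\paragraph{\bf Origin of the tools.}
Besides \cite{CHH}, the proofs draw on the following work. The encoding in Lemma~\ref{lem-encoding} is a quantitative version of the local constructions in \cite{DJ,BZ,Ben}. For $d=3$, the average over vertex orders in Section~\ref{S3.3} is a difference of two $\mu$-numbers of Bagchi and Datta \cite{BD}. Lemma~\ref{lem-separation} is known: its integral over $t$ is due to Burton, Datta, Singh and Spreer \cite{BDSS1}, and the statement for each $t$ follows from Murai's bound on graded Betti numbers \cite{Mur}. We include a short proof. Those papers use such averages to bound Betti numbers, whereas we use them to bound the length of a description. Our tubes are a form of Walkup's handle addition \cite{Wal}.

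\medskip
\paragraph{\bf Consequences for spheres.}
Our upper bounds apply in particular to spheres. There are at most $C^nn^{n/10}$ triangulated $3$-spheres with $n$ tetrahedra, and at most $C^nn^{n/4}$ triangulated $d$-spheres with $n$ facets. We do not answer Gromov's question. Theorem~\ref{thm-tets} shows that any smaller exponent for $3$-spheres must use more than the manifold property.

\medskip
\paragraph{\bf Extension: The exponent for $d\geq4$.}
We do not determine the exponent in Theorem~\ref{thm-high}. Proving that the lower bound is sharp for all $d$ would have a strong consequence. Indeed, the join of a $3$-sphere having $n$ tetrahedra with the boundary of a $(d-3)$-simplex is a $d$-sphere with $(d-2)n$ facets, and the $3$-sphere is one of its $O(n)$ links. Since $(d-2)/\kappa\to0$ as $d\to\infty$, sharpness for all $d$ would imply that there are only $n^{o(n)}$ triangulated $3$-spheres.

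\medskip
\paragraph{\bf Extension: Singular triangulations.}
Topologists often allow identifications among the faces of a single tetrahedron. An edge may then be a loop, in which case an order on the vertices no longer orders the corners of a tetrahedron. Our decomposition does not apply, and we leave the exponent for this class open.

\medskip
\paragraph{\bf Outline.}
Section~\ref{S2} proves the lower bounds in Theorems~\ref{thm-tets} and \ref{thm-high}, and Section~\ref{S3} proves the upper bounds. Section~\ref{S4} proves Theorems~\ref{thm-vertices} and \ref{thm-heawood}.

\section{Lower bound on the number of triangulations}
\label{S2}

The lower bounds in Theorems~\ref{thm-tets} and \ref{thm-high} are special cases of the following statement.

\begin{thm}{\bf [Many ways to add handles]}
\label{thm-lower}
Fix $d\geq3$ and $\Delta$. There is a constant $C=C(d,\Delta)$ such that the following holds for all large $n$. Let $M_0$ be a triangulated $d$-sphere with $n_0\geq n/\log n$ facets, in which every vertex lies in at most $\Delta$ facets. Suppose that $n=n_0+\kappa k$ for an integer $k\geq0$. Then there are at least $C^{-n}n^k$ non-isomorphic triangulated $d$-manifolds with $n$ facets and as many vertices as $M_0$. For $d=3$ they can be taken to triangulate the connected sum of $k$ copies of $S^2\times S^1$.
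\end{thm}

\subsection{Tubes}
\label{S2.1}

Let $P=(p_0,\ldots,p_d)$ and $Q=(q_0,\ldots,q_d)$ be disjoint ordered sets. The simplices
\[
D_i=\{p_i,\ldots,p_d,q_0,\ldots,q_i\},\qquad 0\leq i\leq d,
\]
form the standard staircase triangulation of a prism with ends $P$ and $Q$.

\begin{dfn}{\bf [Tube]}
The \emph{tube} $(P,Q)$ is the lateral boundary of this prism. Its $d(d+1)$ facets are obtained by deleting from some $D_i$ a vertex other than $p_i$ and $q_i$. Its \emph{rungs} are its edges between $P$ and $Q$, namely the pairs $p_aq_b$ with $b\leq a$.\hfill$\spadesuit$
\end{dfn}

A tube triangulates $S^{d-1}\times[0,1]$. Its facets are therefore connected through its interior ridges. Each interior ridge meets both $P$ and $Q$, and so contains a rung.

\begin{lem}{\bf [Adding a tube]}
\label{lem-tube}
Let $M$ be a disjoint union of oriented triangulated $d$-manifolds. Let $P$ be a positively ordered facet and $Q$ a negatively ordered facet, disjoint from $P$, such that no rung of $(P,Q)$ is an edge of $M$. Replace the facets $P$ and $Q$ by the tube. The result is again a disjoint union of oriented triangulated $d$-manifolds, with the same vertices and $\kappa$ more facets. The orientation of the tube depends only on the orderings of $P$ and $Q$.

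For $d=3$, the operation takes the connected sum of two components if $P$ and $Q$ lie in different components, and adds a summand $S^2\times S^1$ otherwise.
\end{lem}

\begin{proof}
Every face of the tube is either a proper face of $P$ or $Q$, or contains a rung. Hence the tube meets $M$ exactly in the boundaries of $P$ and $Q$. The operation thus removes two open balls and glues in $S^{d-1}\times[0,1]$. The number of facets increases by $d(d+1)-2=\kappa$.

The boundary of the oriented prism is the chain $Q-P+L$, where $L$ is supported on the tube and depends only on the orderings. Adding this chain to the fundamental cycle of $M$ cancels $P$ and $Q$, and gives a fundamental cycle of the new complex. The last statement is the usual description of orientable $0$-surgery.
\end{proof}

\subsection{Proof of the lower bounds}
\label{S2.2}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
We add tubes in rounds. Round $i\geq0$ starts from a manifold $M_i$ with $n_i$ facets and adds
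\[
k_i=\min\bigl\{\lfloor n_i/10\rfloor,\,(n-n_i)/\kappa\bigr\}
\]
tubes, all of whose ends are facets of $M_i$. We stop when there are $n$ facets. In every round but the last, $n_{i+1}\geq\frac32n_i$. Hence there are $O(\log\log n)$ rounds, and
\begin{equation}
\label{geometric}
\sum_ik_i=k,\qquad \sum_in_i=O(n),\qquad \sum_ik_i\log(n/n_i)=O(n).
\end{equation}
In one round, the number of facets containing a given vertex is multiplied by at most $d(d+1)$. It therefore stays below $(\log n)^{O(1)}$ throughout.

At any step of round $i$, at least $\frac45n_i$ facets of $M_i$ are still present. For each such facet $P$, only $(\log n)^{O(1)}$ facets contain a vertex that is equal or adjacent to a vertex of $P$ in the current complex. Any other remaining facet $Q$ of $M_i$ can be joined to $P$ by Lemma~\ref{lem-tube}, after ordering $P$ positively and $Q$ negatively. So there are at least $n_i^2/2$ choices at each step, and the number of possible sets of tubes in round $i$ is at least
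\[
\frac{(n_i^2/2)^{k_i}}{k_i!}\geq n_i^{k_i}.
\]
Call the sequence of these sets a \emph{history}. By \eqref{geometric}, there are at least $n^k\ee^{-O(n)}$ histories.

It remains to bound the number of histories whose outcome is isomorphic to a given complex $M$. For each such history, choose an isomorphism and transport the history to the vertex set of $M$. A tube inside $M_{i+1}$, with its vertex labels, is determined by its ordered facet $(p_0,\ldots,p_{d-1},q_0)$, because its other facets are reached by crossing ridges. Thus, given $M_{i+1}$, there are at most $2^{(d+1)!\,n_{i+1}}$ possibilities for the tubes of round $i$, and these tubes determine $M_i$. By \eqref{geometric}, there are $\ee^{O(n)}$ transported histories.

The original history is determined by the transported one together with an isomorphism from its initial complex to $M_0$. By \eqref{aut}, there are $O(n)$ such isomorphisms. Hence every isomorphism class arises from $\ee^{O(n)}$ histories, which proves the claim.
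\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm-tets} and \ref{thm-high}]
The simplices $\{i,i+1,\ldots,i+d+1\}$, $1\leq i\leq m$, form a $(d+1)$-ball. Its boundary $\Sigma_m$ is a $d$-sphere with $m+d+1$ vertices and $dm+2$ facets, and each vertex lies in a bounded number of facets.

Since $\gcd(d,\kappa)=\gcd(d,2)$ and $(d+1)n$ is even, we can choose $m$ between $n/\log n$ and $n/\log n+\kappa$ such that $dm+2\equiv n\pmod\kappa$. Theorem~\ref{thm-lower} with $M_0=\Sigma_m$ has $k=n/\kappa-O(n/\log n)$. This gives the lower bounds in \eqref{main1} and in Theorem~\ref{thm-high}.

For \eqref{main2}, take $d=3$ and $m=v-4$, so that $\Sigma_m$ has $v$ vertices and $3v-10$ tetrahedra. The tetrahedra $\{i,i+2,i+3,i+4\}$ and $\{i+2,i+3,i+4,i+6\}$ of $\Sigma_m$ share a triangle, and $\{i,i+6\}$ is not an edge. We may therefore replace them by three tetrahedra around this new edge. Doing this for at most nine widely separated values of $i$, we obtain a sphere $M_0$ with $v$ vertices, $n_0\equiv n\pmod{10}$ and $3v-10\leq n_0<3v$. Theorem~\ref{thm-lower} now applies with $k\geq(n-3v)/10$.
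\end{proof}

\section{Upper bound on the number of triangulations}
\label{S3}

The upper bounds in Theorems~\ref{thm-tets} and \ref{thm-high} follow from a single estimate. Put
\begin{equation}
\label{Rdef}
R_d(n,b)=\frac{(d-2)\,n}{2(d+2)}-\frac{12\,b}{(d-1)(d+1)(d+2)},
\end{equation}
and note that $R_3(n,v)=(n-3v)/10$.

\begin{thm}{\bf [Upper bound in terms of face numbers]}
\label{thm-upper}
For every $d\geq3$ there is a constant $C$ such that the number of triangulated $d$-manifolds $M$ with $n$ facets and $|\cB(M)|=b$ is at most $C^n\,n^{R_d(n,b)}$.
\end{thm}

In Section~\ref{S3.1} we reduce the count to finding a small generating set of ridges. In Section~\ref{S3.2} we construct such a set greedily from an order on the vertices, and in Section~\ref{S3.3} we estimate its size for a random order.

\subsection{Triangulations are determined by generating sets}
\label{S3.1}

\begin{dfn}{\bf [Generating set]}
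\label{def-gen}
A set $\cR$ of ridges of $M$ is \emph{generating} if the remaining ridges can be listed as $r_1,r_2,\ldots$ in such a way that each $r_j$ contains a hinge $\tau_j$ with the following property: every ridge other than $r_j$ that contains $\tau_j$ belongs to $\cR\cup\{r_1,\ldots,r_{j-1}\}$.\hfill$\spadesuit$
\end{dfn}

The hinges $\tau_j$ are distinct, because $r_j$ is the last ridge in the list that contains $\tau_j$.

\begin{lem}{\bf [Encoding lemma]}
\label{lem-encoding}
The number of triangulated $d$-manifolds with $n$ facets that have a generating set of size at most $g$ is at most $C^n\,n^{g-n}$.
\end{lem}

\begin{proof}
Label the facets of $M$ by $1,\ldots,n$, and order the vertices of each facet. A \emph{side} is a facet together with one of its ridges, so every ridge has two sides. The \emph{gluing table} records two items for each side. The first is the label of the facet across the ridge. The second is the permutation of $\{0,\ldots,d\}$ that matches the positions of the vertices in the two facets, with the two vertices outside the ridge matched to each other.

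By (F2), the table determines which positions hold the same vertex, and hence it determines $M$. Two choices of labels and orderings give the same table only if they differ by an automorphism. By \eqref{aut}, $M$ therefore has at least $(n-1)!$ different tables.

We encode a table as follows. Fix a generating set $\cR$ with $|\cR|\leq g$, and fix $r_j,\tau_j$ as in Definition~\ref{def-gen}.
\begin{enumerate}
\item[--] For every side, record the permutation.
\item[--] For every ridge in $\cR$, mark one side as active and the other as passive. At the active side, record the label of the facet across the ridge.
\item[--] For every $j$, mark both sides of $r_j$ with the position of $\tau_j$ in the corresponding facet.
\end{enumerate}
Each side has at most $d+2$ possible marks, so there are at most $((d+1)!\,(d+2))^{(d+1)n}\,n^g$ codes.

The code determines the table. Initially the gluings along the ridges in $\cR$ are known. Take a side that is marked with a hinge $\tau$. Leave its facet through the other ridge containing $\tau$, and continue around $\tau$ for as long as the gluings are known. The recorded permutations let us follow the position of $\tau$. If the walk reaches a side that is marked with $\tau$, then glue this side to the starting one.

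This rule never makes a mistake, because the only sides marked with $\tau=\tau_j$ are the two sides of $r_j$. Once the gluings along $r_1,\ldots,r_{j-1}$ are known, the rule recovers the gluing along $r_j$. Repeating it for as long as possible therefore recovers the whole table. Dividing the number of codes by $(n-1)!$ gives the claim.
\end{proof}

\subsection{The greedy decomposition}
\label{S3.2}

Fix a total order on the vertices of $M$. For $\sigma\in\cB(M)$, let $W_\sigma$ be the set of vertices of the link $S_\sigma$ that are smaller than the largest vertex of $\sigma$. Put
\[
\beta_\sigma=\beta(S_\sigma[W_\sigma]).
\]

\begin{lem}{\bf [Decomposition lemma]}
\label{lem-decomp}
For every order on its vertices, a triangulated $d$-manifold $M$ with $n$ facets has a generating set of size at most
\[
n+\sum_{\sigma\in\cB(M)}(\beta_\sigma-1).
\]
\end{lem}

\begin{proof}
The \emph{base} of a ridge or facet is the set of its $d-2$ smallest vertices. Let $\nu_\sigma$ be the number of facets with base $\sigma$, so that $\sum_\sigma\nu_\sigma=n$. Write each $\sigma\in\cB(M)$ as an increasing sequence, and process these faces in lexicographic order. We build the set $\cR$ and the list $r_1,r_2,\ldots$ together, and we call a ridge \emph{known} once it is in either of them. At stage $\sigma$ we make all ridges containing $\sigma$ known, while adding at most $\beta_\sigma+\nu_\sigma-1$ ridges to $\cR$. Summing over $\sigma$ then proves the lemma.

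The triangles, edges and vertices of the $2$-sphere $S_\sigma$ correspond to the facets, ridges and hinges containing $\sigma$. Suppose that an edge $e$ of $S_\sigma$ has an endpoint in $W_\sigma$. Then the base of the ridge $\sigma\cup e$ precedes $\sigma$ lexicographically, so this ridge is known at the start of stage $\sigma$.

Consider the graph whose nodes are the triangles of $S_\sigma$, with two triangles adjacent when they share a known edge. All triangles around a vertex of $W_\sigma$ lie in one component of this graph. Adjacent vertices of $W_\sigma$ lie in a common triangle, and so give the same component. Thus the triangles that meet $W_\sigma$ lie in at most $\beta_\sigma$ components. The other triangles correspond to the $\nu_\sigma$ facets with base $\sigma$. Hence there are at most $\beta_\sigma+\nu_\sigma$ components, and we can make the graph connected by adding at most $\beta_\sigma+\nu_\sigma-1$ ridges to $\cR$.

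The edges of $S_\sigma$ that are still unknown now form a forest. Indeed, by the Jordan curve theorem, a cycle of unknown edges would disconnect the graph of triangles. If the forest has an edge, then it has a leaf $w$, lying in a unique unknown edge $e$. The ridge $\sigma\cup e$ is then the only unknown ridge containing the hinge $\sigma\cup\{w\}$, so we may append it to the list. We repeat this until the forest has no edges, which completes stage $\sigma$.
\end{proof}

\subsection{Choosing the order at random}
\label{S3.3}

\begin{lem}{\bf [Components of a random induced subgraph]}
\label{lem-separation}
Let $S$ be a triangulated $2$-sphere with $m$ vertices. Let $W$ contain each vertex independently with probability $t$. Then
\[
\E[\beta(S[W])]-1\leq (m-3)\,t(1-t)^3-(1-t)^3.
\]
\end{lem}

\begin{proof}
We use induction on $m$. For $m=4$ both sides equal $-(1-t)^4$. For $m\geq5$, a classical theorem of Steinitz \cite{SR} provides an edge $xy$ whose contraction gives a triangulated $2$-sphere $S'$ with $m-1$ vertices.

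Couple the random subsets $W$ of $S$ and $W'$ of $S'$ so that they agree on the vertices other than $x$, $y$ and the merged vertex. Condition on this common part $W_0$, and put $c=\beta(S[W_0])$. Let $X$ and $Y$ be the sets of components of $S[W_0]$ that contain a neighbour of $x$ and of $y$, respectively. Then
\begin{align*}
\E[\beta(S[W])\mid W_0]&=c+t(1-t)\bigl(2-|X|-|Y|\bigr)+t^2\bigl(1-|X\cup Y|\bigr),\\
\E[\beta(S'[W'])\mid W_0]&=c+t\bigl(1-|X\cup Y|\bigr).
\end{align*}
The difference is $t(1-t)(1-|X\cap Y|)$. The edge $xy$ lies in two triangles $xyz$ and $xyz'$, and $X\cap Y$ is non-empty whenever $z$ or $z'$ lies in $W_0$. Hence
\[
\E[\beta(S[W])]-\E[\beta(S'[W'])]\leq t(1-t)\cdot(1-t)^2,
\]
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-upper}]
Order the vertices of $M$ by independent heights that are uniform on $[0,1]$. Put $k=d-2$, and fix $\sigma\in\cB(M)$. The largest height in $\sigma$ has density $kt^{k-1}$. Given that it equals $t$, the set $W_\sigma$ contains each vertex of $S_\sigma$ independently with probability $t$.

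Let $F_\sigma$ be the number of triangles in $S_\sigma$. By Euler's formula, $S_\sigma$ has $F_\sigma/2+2$ vertices. Lemma~\ref{lem-separation} gives
\begin{align*}
\E[\beta_\sigma-1]&\leq\int_0^1kt^{k-1}\Bigl[\bigl(\tfrac12F_\sigma-1\bigr)t(1-t)^3-(1-t)^3\Bigr]\,\mathrm{d}t\\
&=\frac{6\,\bigl(\frac12kF_\sigma-2k-4\bigr)}{(k+1)(k+2)(k+3)(k+4)}.
\end{align*}
Every facet contains $\binom{k+3}{3}$ members of $\cB(M)$, so $\sum_\sigma F_\sigma=\binom{k+3}{3}n$. Therefore
\[
\E\Bigl[\sum_{\sigma\in\cB(M)}(\beta_\sigma-1)\Bigr]\leq\frac{kn}{2(k+4)}-\frac{12\,b}{(k+1)(k+3)(k+4)}=R_d(n,b).
\]
Some order does at least as well as this average. By Lemma~\ref{lem-decomp}, $M$ has a generating set of size at most $n+R_d(n,b)$. The claim now follows from Lemma~\ref{lem-encoding}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm-tets} and \ref{thm-high}]
For $d=3$, Theorem~\ref{thm-upper} is the upper bound in \eqref{main2}. Summing over $v\leq4n$ gives the upper bound in \eqref{main1}.

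For $d\geq4$ we bound $b=|\cB(M)|$ from below. The link $L$ of a vertex is a $(d-1)$-dimensional homology sphere. Its $h$-vector therefore satisfies $h_i\geq0$ and $h_i=h_{d-i}$ (see \cite[Chapter II]{Sta}). The link has $\sum_ih_i$ facets, and its number of faces with $d-3$ vertices is
\[
\sum_{i=0}^d\binom{d-i}{3}h_i=\sum_{i=0}^d\frac12\Bigl[\binom i3+\binom{d-i}3\Bigr]h_i\geq\frac{d(d-2)(d-4)}{48}\sum_{i=0}^dh_i.
\]
The last step uses the identity
\[
\frac12\Bigl[\binom i3+\binom{d-i}3\Bigr]=\frac{d(d-2)(d-4)}{48}+\frac{d-2}{4}\Bigl(i-\frac d2\Bigr)^2.
\]
When we sum over the vertices of $M$, each member of $\cB(M)$ is counted $d-2$ times and each facet $d+1$ times. Hence $b\geq(d+1)d(d-4)n/48$, and \eqref{Rdef} gives
\[
R_d(n,b)\leq\Bigl(\frac{d-2}{2(d+2)}-\frac{d(d-4)}{4(d-1)(d+2)}\Bigr)n=a_dn.
\]
It remains to sum the bound of Theorem~\ref{thm-upper} over the $O(n)$ possible values of $b$.
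\end{proof}

\section{Triangulations with few vertices}
\label{S4}

In this section $d=3$. A tube then has ten rungs and twelve tetrahedra. Four of these tetrahedra have three vertices in $P$, four have two, and four have one.

Our construction starts from a manifold that depends on an odd integer $u\to\infty$, and doubles the number of vertices a fixed number of times. The terms $o(1)$ and $O(\cdot)$ below may depend on the number of doublings. They are uniform over all choices made in the construction.

\subsection{Doubling the number of vertices}
\label{S4.1}

\begin{dfn}{\bf [$\rho$-family]}
\label{def-family}
Let $M$ be an oriented triangulated $3$-manifold with $m$ vertices, and let $\rho>0$ be fixed. A \emph{$\rho$-family} is a set $\cF$ of distinct tetrahedra of $M$, each with a positive ordering, such that:
\begin{enumerate}
\item[(R1)] $|\cF|\geq(\rho-o(1))m^2$.
\item[(R2)] Every vertex occupies each of the four positions in at most $(\rho+o(1))m$ members of $\cF$.
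\item[(R3)] Every pair of vertices lies in $O(1)$ members of $\cF$.\hfill$\spadesuit$
\end{enumerate}
\end{dfn}

\begin{lem}{\bf [A starting manifold]}
\label{lem-start}
For odd $u\to\infty$, the connected sum of $u^2-1$ copies of $S^2\times S^1$ has a triangulation with $8u$ vertices and a $\frac1{90}$-family.
\end{lem}

\begin{proof}
Take four disjoint cycles of length $2u$. Split the vertices of each cycle into $u$ consecutive pairs, called $A_i$, $B_i$, $A_i'$ and $B_i'$, respectively, with $i\in\Z/u\Z$. The join of the first two cycles and the join of the last two cycles are $3$-spheres. Orient them arbitrarily.

For each $(i,j)$ we add a tube from $P=A_i\cup B_j$ to $Q=A'_{i+j}\cup B'_{i+2j}$. Since $u$ is odd, any two of $i$, $j$, $i+j$, $i+2j$ determine $(i,j)$. Hence different tubes have different ends and no common rung. To order the ends, choose
\[
p_2\in A_i,\qquad p_3\in B_j,\qquad q_0\in A'_{i+j},\qquad q_2\in B'_{i+2j}
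\]
uniformly at random, and place the remaining vertices so that $P$ is positive and $Q$ is negative. By Lemma~\ref{lem-tube}, the result has the required topological type.

The tube contains the tetrahedron $\{p_2,p_3,q_0,q_2\}$. Give it a uniformly random positive ordering, and put it in $\cF$ with probability $\frac{32}{45}$. All choices are independent. With $m=8u$, the expected size of $\cF$ is $\frac{32}{45}u^2=m^2/90$. Each vertex lies in $u$ tubes, so the expected number of times that it occupies a given position is $u\cdot\frac12\cdot\frac14\cdot\frac{32}{45}=m/90$. By Chernoff's inequality, (R1) and (R2) hold with probability tending to $1$. Every pair of vertices lies in at most one member of $\cF$, which gives (R3).
\end{proof}

We use the following form of the Pippenger--Spencer theorem \cite{PS}, which is contained in Kahn's theorem \cite{Kah}. The \emph{codegree} of two nodes of a hypergraph is the number of hyperedges containing both.

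\begin{prop}{\bf [Colouring hypergraphs with small codegrees]}
\label{prop-kahn}
For all $r\geq2$ and $\varepsilon>0$ there is a $\delta>0$ with the following property. If an $r$-uniform hypergraph has all degrees at most $D$ and all codegrees at most $\delta D$, then its hyperedges can be partitioned into at most $(1+\varepsilon)D$ matchings.
\end{prop}

\begin{lem}{\bf [Doubling lemma]}
\label{lem-doubling}
Let $\rho\leq\frac1{10}$. Let $M$ and $M'$ be oriented triangulated $3$-manifolds on disjoint sets $V$ and $V'$ of $m$ vertices each, with $\rho$-families $\cF$ and $\cF'$. For some $s=(\rho-o(1))m^2$, there are at least $m^{(2-o(1))s}$ sets of $s$ tubes $(P,Q)\in\cF\times\cF'$ that can all be added to $M\sqcup M'$.

Each resulting manifold has a $\rho$-family and a $3\rho$-family. As a complex on $V\cup V'$, it determines $M$, $M'$ and the pairs of tetrahedra that were joined.
\end{lem}

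\begin{proof}
Reverse the orientation of $M'$, so that the members of $\cF'$ are negatively ordered. Define a $12$-uniform hypergraph whose nodes are the members of $\cF$, the members of $\cF'$ and the pairs in $V\times V'$. Each $(P,Q)\in\cF\times\cF'$ gives a hyperedge consisting of $P$, $Q$ and the ten rungs of the tube $(P,Q)$. By Lemma~\ref{lem-tube}, all tubes in a matching can be added.

\medskip\noindent
\textbf{Step 1: Degrees and codegrees.}
By (R1), there are at least $(\rho^2-o(1))m^4$ hyperedges. By (R2), each member of $\cF\cup\cF'$ has degree at most $(\rho+o(1))m^2$, and each pair in $V\times V'$ has degree at most
\[
10(\rho+o(1))^2m^2\leq(\rho+o(1))m^2.
\]
Two tetrahedra have codegree at most $1$. A tetrahedron and a pair have codegree $O(m)$, by (R2). Two distinct pairs involve two distinct vertices in $V$ or in $V'$. By (R3) and (R2), this leaves $O(1)$ choices for the tetrahedron on that side and $O(m)$ for the other. So all codegrees are $O(m)$.

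\medskip\noindent
\textbf{Step 2: Many matchings.}
We use a standard sparsification argument. Let $\eta=1/\log\log m$, and retain each hyperedge independently with probability $\pi=m^{\eta-2}$. By Chernoff's inequality, with probability tending to $1$, at least $(\rho^2-o(1))m^{2+\eta}$ hyperedges are retained and all degrees are at most $(\rho+o(1))m^\eta$. There are $O(m^4)$ pairs of nodes, and each retains nine or more common hyperedges with probability $O(m^{9(\eta-1)})$. So, with probability tending to $1$, all codegrees are at most $8$.

On these events, the largest matching in the partition from Proposition~\ref{prop-kahn} has at least $s=(\rho-o(1))m^2$ hyperedges. Let $N$ be the number of matchings of size $s$ in the original hypergraph. A union bound gives $N\pi^s\geq\frac12$, and hence $N\geq m^{(2-o(1))s}$.

\medskip\noindent
\textbf{Step 3: The new families.}
We order the tetrahedra of a tube according to patterns, writing $p$ for a vertex of $P$ and $q$ for a vertex of $Q$. Among the four tetrahedra with two vertices in $P$, order two as $ppqq$ and two as $qqpp$. Order the other eight as $pppq$ or $qqqp$. Swapping the first two entries preserves each pattern, so all these orderings can be made positive. By Lemma~\ref{lem-tube}, the same orderings work for every tube.

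For $c=1$ take the first four tetrahedra of every tube, and for $c=3$ take all twelve. This gives $4cs=(c\rho-o(1))(2m)^2$ ordered tetrahedra, which is (R1). In each position, exactly $2c$ of the chosen tetrahedra of a tube have a vertex of $P$, and $2c$ have a vertex of $Q$. Each member of $\cF\cup\cF'$ is an end of at most one tube. So a vertex occupies a given position at most $2c(\rho+o(1))m=(c\rho+o(1))\,2m$ times, which is (R2). A pair in $V\times V'$ is a rung of at most one tube, while a pair inside $V$ or $V'$ lies in $O(1)$ tubes. This gives (R3).

\medskip\noindent
\textbf{Step 4: Recovery.}
The tetrahedra that meet both $V$ and $V'$ are exactly those of the tubes. The tetrahedra of one tube are connected through common rungs, and different tubes have no common rung. Hence the complex determines the tubes as subcomplexes. It therefore determines their ends, and also $M$ and $M'$.
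\end{proof}

\subsection{Proof of Theorems \ref{thm-vertices} and \ref{thm-heawood}}
\label{S4.2}

Start from Lemma~\ref{lem-start}, and apply Lemma~\ref{lem-doubling} twice, each time to two copies of the current manifold. This raises $\rho$ from $\frac1{90}$ to $\frac1{30}$ and then to $\frac1{10}$. Let $\cA_0$ consist of the resulting manifold, which has $m_0=32u$ vertices.

Put $m_j=2^jm_0$. Suppose that $\cA_j$ is a set of complexes on the vertex set $\{1,\ldots,m_j\}$, each with one chosen orientation and $\frac1{10}$-family. Let $\cA_{j+1}$ consist of all complexes obtained by applying Lemma~\ref{lem-doubling} to an ordered pair of members of $\cA_j$, with the vertex labels of the second shifted by $m_j$. By the last statement of the lemma,
\[
|\cA_{j+1}|\geq|\cA_j|^2\,m_j^{(1/5-o(1))m_j^2}.
\]
By induction, for every fixed $j$,
\begin{equation}
\label{Aj}
\log|\cA_j|\geq\Bigl(\frac{1-2^{-j}}{10}-o(1)\Bigr)m_j^2\log m_j.
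\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-vertices}]
A triangulated $3$-manifold with $v$ vertices and $n$ tetrahedra has $2n$ triangles and Euler characteristic $0$. It therefore has $n+v$ edges, and so $n\leq v^2/2$. By \eqref{main1},
\[
\log U(v)\leq\tfrac1{10}\,v^2\log v+O(v^2).
\]
For the lower bound, fix $j$ and take the largest odd $u$ with $m_j\leq v$. Then $v-m_j=O(1)$. In each member of $\cA_j$, add the missing vertices one at a time by subdividing a tetrahedron. These subdivisions can be undone, so we obtain $|\cA_j|$ distinct complexes on $\{1,\ldots,v\}$. Hence $U(v)\geq|\cA_j|/v!$. Apply \eqref{Aj}, and then let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-heawood}]
The lower bound is \eqref{heawood}. For the upper bound, Lemma~\ref{lem-tube} shows that the members of $\cA_j$ triangulate a connected sum of $h_j=h_j(u)$ copies of $S^2\times S^1$. A doubling with $s$ tubes turns two manifolds with $h$ summands each into one with $2h+s-1$ summands. Therefore $h_j=(\theta_j+o(1))m_j^2$, where $\theta_0>0$ is a constant and $\theta_{j+1}=\frac12\theta_j+\frac1{40}$. In particular,
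\[
\theta_j\geq\frac{1-2^{-j}}{20}.
\]
Fix $j\geq1$. Given a large $h$, take the least odd $u$ with $h_j(u)\geq h$. Then $h_j(u)=(1+o(1))h$. The last doubling uses $(\frac1{40}-o(1))m_j^2$ tubes, so we may omit $h_j(u)-h=o(m_j^2)$ of them. What remains is a triangulation of the connected sum of exactly $h$ copies of $S^2\times S^1$, with
\[
m_j\leq(1+o(1))\sqrt{\frac{20h}{1-2^{-j}}}
\]
vertices. Letting $j\to\infty$ completes the proof.
\end{proof}

\end{document}
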